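\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Three free boundary minimal discs]{Existence of three free boundary minimal discs via chains of necks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Riemannian three-ball with strictly mean convex boundary contains at least three embedded free boundary minimal discs. No genericity or interior curvature assumption is made. We also construct a positively curved three-ball, with concave boundary, that contains no properly embedded free boundary minimal disc. Together, these results answer a problem stated by Sarnataro, Stryker, Wang and Zhou. The main step shows that many sheets of a degenerate stable disc, joined by a chain of necks, produce min-max values slightly larger than the multiples of its area.
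\end{abstract}

\maketitle

\section{Introduction}

Let $(M^3,g)$ be a smooth Riemannian manifold diffeomorphic to the closed three-ball. By a \textsl{minimal disc} we mean a smooth embedded disc $\Sigma$, with $\Sigma\cap\partial M=\partial\Sigma$, which has zero mean curvature and meets $\partial M$ orthogonally. A \textsl{minimal sphere} is always embedded in the interior of $M$. We call $(M,g)$ a \textsl{mean convex ball} if $\partial M$ has strictly positive mean curvature, and we write $|\Sigma|$ for area.

The equatorial discs of the Euclidean ball form a copy of $\R\mathbb{P}^2$, so Lusternik--Schnirelmann theory suggests that three minimal discs should survive any change of metric. Struwe \cite{St} found a possibly branched solution in convex bodies of $\R^3$, and Gr\"uter--Jost \cite{GJ} an embedded one. For strictly convex balls of non-negative Ricci curvature, Haslhofer--Ketover \cite{HK} obtained two discs when the metric is generic. Sarnataro--Stryker--Wang--Zhou \cite{SSWZ} recently obtained three for all metrics in that class, and \textsl{one} in every mean convex ball. They ask \cite[Problem 2]{SSWZ} for three discs in any Riemannian three-ball. We prove this for all mean convex balls.

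\begin{thm}\label{thm:three}
Every mean convex ball contains at least three distinct minimal discs.
\end{thm}

Without an assumption on the boundary, the answer is negative.

\begin{thm}\label{thm:none}
There is a metric of positive sectional curvature on the closed three-ball which admits no minimal disc.
\end{thm}

Two things can go wrong when one looks for discs by min-max methods. The procedure may return closed spheres, and it may return multiples of a single stable disc. Approximation by generic metrics does not cure the second problem, because distinct discs may collapse onto the same degenerate stable disc in the limit.

Such collapse was described by Ambrozio--Buzano--Carlotto--Sharp in \cite{ABCS} (see \cite{ABCS19} for surfaces with boundary). Counting the topology and the index carried by the bubbles, they show that a degenerating minimal sphere consists of $m$ ordered sheets joined by exactly $m-1$ catenoidal necks, and that each neck accounts for one unstable direction. We use this picture in reverse. We take $m$ sheets near a degenerate disc, join them by $m-1$ half-necks, and treat the necks, the position and the spread of the chain as $m+1$ min-max parameters.

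To state the outcome, let $\lambda_1(\Sigma)$ be the first eigenvalue of the second variation of area. Following Song \cite{So}, we say that $\Sigma$ is \textsl{expanding} if the nearby leaves of the foliation in Lemma \ref{lem:collar} have mean curvature vector pointing away from $\Sigma$ on both sides.

\begin{thm}\label{thm:window}
Let $\Sigma$ be an expanding minimal disc of area $A$ in a mean convex ball, with $\lambda_1(\Sigma)=0$. There are $m_0$ and $C$, depending only on the metric near $\Sigma$, with the following property. For every even $m\geq m_0$ there are pairwise disjoint minimal discs or spheres $\Gamma_j$ and positive integers $m_j$ such that
\[
mA<\sum_j m_j|\Gamma_j|\leq mA+\frac{C}{m}.
\]
\end{thm}

This is an analogue of a theorem of Hingston \cite{Hi} on iterates of a degenerate closed geodesic, and we use it in a similar way. Families with many sheets and necks also appear in Wang--Zhou's construction of a second minimal sphere in $S^3$ \cite{WZ26}, where the aim is to push the area below $mA$. What is new here is the strict lower bound. Theorem \ref{thm:window} leads to the following more precise form of Theorem \ref{thm:three}.

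\begin{thm}\label{thm:finite}
If a mean convex ball contains only finitely many minimal discs, then it contains three unstable minimal discs which pairwise intersect and have distinct areas.
\end{thm}

\begin{cor}\label{cor:seven}
Suppose that a mean convex ball contains no minimal sphere (for instance, it is a domain of $\R^3$). If it contains a strictly stable minimal disc, then it contains at least seven minimal discs.
\end{cor}

To remove spheres and the remaining stable discs, we change the metric in such a way that no new minimal disc of bounded area is created. This is a smooth variant of the cylindrical ends of Song \cite{So}, which Wang--Zhou \cite{WZ23} adapted to Simon--Smith theory. Theorem \ref{thm:none} is independent of the rest and relies on a weighted version of the eigenvalue estimate of Choi--Wang \cite{CW}.

\section{Some preparatory results}\label{sec:prep}

We first record the compactness and min-max theorems that we shall quote. Here $N$ is a smooth closed three-ball.

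\begin{thm}\label{thm:cpt}
Let $h_n\to h$ smoothly, where all these metrics make $N$ a mean convex ball. Let $S_n$ be a minimal disc or sphere for $h_n$, with $|S_n|\leq\Lambda$. Then a subsequence converges in Hausdorff distance to a minimal disc or sphere for $h$, of area at most $\Lambda$.
\end{thm}

Indeed, the area bounds the length of the boundary, and hence the total curvature by Gauss--Bonnet. Thus \cite{CS,Wh87,FL} give smooth convergence, with multiplicity and away from finitely many points, to a connected embedded free boundary minimal surface; see also \cite{ABCS19}. The limit is two-sided, so the sheets are ordered. If it were neither a disc nor a sphere, it would contain a closed curve crossing another closed curve, or a proper arc, exactly once. These curves would lift to the top sheet of $S_n$, which is impossible.

A \textsl{family} is a map $\Phi$ from a finite cubical complex $X$ to properly embedded discs in $N$, allowed to degenerate to points of $\partial N$, which is continuous in the unparametrized smooth topology. Each $\Phi(x)$ has two sides, namely $\emptyset$ and $N$ if it is a point. The sides form a double cover of $X$. If $\Phi$ maps a subcomplex $Z$ to points, this cover has the section $\emptyset$ over $Z$, and so defines a class $\alpha\in H^1(X,Z;\mathbb{Z}_2)$. We call $\Phi$ a \textsl{$k$-sweepout} if $\alpha^k\neq0$, and set
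\[
\omega_k(h)=\inf\Big\{\max_{x}|\Phi(x)|_h\ :\ \Phi\text{ is a $k$-sweepout}\Big\},\qquad k=1,2,3.
\]
These numbers are continuous in $h$, and positive by the relative isoperimetric inequality.

\begin{thm}\label{thm:minmax}
Let $(N,h)$ be a mean convex ball. Let $\Phi$ be either a $k$-sweepout, or a family of discs over a cube $X$ with $Z=\partial X$. Let $L$ be the infimum of the maximal area among families homotopic to $\Phi$ relative to $Z$. If $L>\max_{Z}|\Phi|$, then
\[
L=\sum_j m_j|\Gamma_j|
\]
for pairwise disjoint minimal discs or spheres $\Gamma_j$ and positive integers $m_j$. For a $k$-sweepout, one can require that $m_j=1$ whenever $\Gamma_j$ is unstable.
\end{thm}

This is the free boundary Simon--Smith theorem \cite{GJ,Jo,Li,Fr}, with the topological control of \cite{FS}. The last assertion is the multiplicity one theorem of \cite{SSWZ}, the free boundary counterpart of \cite[Theorem B]{WZ23}. It is used only in Step 3 of Section \ref{sec:three}.

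We shall often work in coordinates $(p,t)\in\Sigma\times I$ in which $\partial_t$ is tangent to the ambient boundary and
\begin{equation}\label{eq:coord}
g=\varphi^2dt^2+g_t,\qquad dA_{g_t}=J\,dA_{g_0}.
\end{equation}
The slices then meet the boundary orthogonally and have mean curvature $\varphi^{-1}\partial_t\log J$. The strong maximum principle and Hopf's lemma give:
\begin{enumerate}
\item[(MP)] If $t$ attains its minimum $t_0$ on a connected free boundary minimal surface $S$, and $\partial_tJ\leq0$ on $\{t=t_0\}$, then $S$ is that slice.
\end{enumerate}
Let $P$ be a plane with unit normal $n$. Denote by $n^\top$ and $n^\perp$ the components of $n$ tangent and normal to the slice. Since $\mathcal{L}_{\partial_t}g=2\varphi\,\partial_t\varphi\,dt^2+\partial_tg_t$, we have
\begin{equation}\label{eq:div}
\dv_P(\chi(t)\partial_t)=\chi'|n^\top|^2+\chi\big(\partial_t\log J+O(|n^\top|^2)\big).
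\end{equation}

The next construction is standard, cf.\ \cite{Am,So}.

\begin{lem}\label{lem:collar}
A minimal disc or sphere $\Sigma$ is the slice $\{t=0\}$ of coordinates \eqref{eq:coord} such that:
\begin{enumerate}
\item if $\lambda_1\neq0$, then $\partial_tJ$ has the sign of $\lambda_1t$;
\item if $\lambda_1=0$, then $|J-1|\leq C|t|^3$, and on each slice $\partial_tJ$ is positive, negative or identically zero.
\end{enumerate}
\end{lem}

\begin{proof}
Define graphs over $\Sigma$ using the flow of a vector field which extends the unit normal and is tangent to $\partial M$. The mean curvature $H(w)$ of the graph of $w$ has linearization $-\mathcal{J}w$, where $\mathcal J$ is the Jacobi operator. Orthogonality to $\partial M$ linearizes to the Robin condition of the second variation. Let $f_1>0$ be the normalized first eigenfunction.

Since $\lambda_1$ is simple, the implicit function theorem gives functions $w_t$, with graphs orthogonal to $\partial M$, and constants $c(t)$ such that
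\[
H(w_t)=\lambda_1w_t+c(t)f_1,\qquad \int_\Sigma w_tf_1=t.
\]
Differentiating and pairing with $f_1$ yields $c(t)=O(t^2)$ and $w_t=tf_1+O(t^2)$. So the graphs foliate a neighbourhood of $\Sigma$, and the flow of $\nabla t/|\nabla t|^2$ provides the coordinates. Both assertions follow from the formula for $H(w_t)$.
\end{proof}

We also need the maximum principle of Solomon--White \cite{SW} up to the boundary.

\begin{lem}\label{lem:sw}
Let $\Gamma$ be a stable minimal disc or sphere in $M$. Let $V$ be a $2$-varifold which is stationary for vector fields tangent to $\partial M$ and integral in the interior. If near $\Gamma$ the support of $V$ lies on one side of $\Gamma$, then $V$ is the sum of a multiple of $\Gamma$ and a varifold whose support is disjoint from $\Gamma$.
\end{lem}

\begin{proof}
If $\Gamma\subset\spt V$, we may subtract one copy of $\Gamma$ and retain the hypotheses. After finitely many steps $\spt V$ misses a closed disc $U$ in the interior of $\Gamma$. We show that it then misses $\Gamma$.

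Orient $\Gamma$ so that $\spt V$ lies on the negative side. Add to $\mathcal J$ a large potential supported in $U$, so that the first Robin eigenvalue becomes negative. The corresponding eigenfunction $\psi>0$ satisfies $\mathcal J\psi>0$ off the interior of $U$. Choose $s_0$ with $s_0f_1>\psi$ and consider the graphs of $\eps(sf_1-\psi)$ for $0\leq s\leq s_0$. We make them orthogonal to $\partial M$ by adding functions of size $O(\eps^2)$ which vanish on $\partial\Gamma$ and have the appropriate normal derivative.

For small $\eps$ these graphs foliate a neighbourhood of $\Gamma$, and their parts over $U$ miss $\spt V$. Elsewhere their mean curvature is
\[
\eps(s\lambda_1f_1+\mathcal J\psi)+O(\eps^2)>0.
\]
If $\spt V$ met $\Gamma$, then $s$ would have a maximum $s_*\in(0,s_0)$ on $\spt V$. Take coordinates \eqref{eq:coord} for this foliation and $s_1$ slightly less than $s_*$. By \eqref{eq:div}, the field $(s-s_1)_+^2\partial_s$ has positive divergence on every plane at every point of $\spt V\cap\{s>s_1\}$. Cutting it off in $\{s>s_*\}$, we contradict stationarity.
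\end{proof}

A ball may contain infinitely many minimal spheres, but there is always an outermost collection.

\begin{lem}\label{lem:outer}
In a mean convex ball $M$ there is a finite, possibly empty, union $O$ of disjoint closed balls bounded by stable minimal spheres, with the following properties. The set $M\setminus O$ contains no minimal sphere, and in the collar of each component of $\partial O$ the derivative of $J$ in the direction away from $O$ is positive outside $O$.
\end{lem}

\begin{proof}
By the curvature estimates for stable surfaces, the stable minimal spheres of area at most $|\partial M|$ form a smoothly compact set. In particular the balls they bound have volume bounded below. Limits of disjoint such balls are disjoint, by the maximum principle. Hence some disjoint union $O$ of such balls has maximal volume.

Suppose that $B$ is a ball with $\partial B$ in the interior of $M\setminus O$, and that the mean curvature vector of $\partial B$ vanishes or points out of $B$. Minimize area in the isotopy class of $\partial M$ in the closure of $M\setminus(O\cup B)$. By Meeks--Simon--Yau \cite{MSY}, a minimizing sequence converges to a disjoint union of stable minimal spheres of total area at most $|\partial M|$. Each member of the sequence encloses $O\cup B$, so the outermost limit spheres enclose $O\cup B$ too. This contradicts maximality. Both claims follow, the second by Lemma \ref{lem:collar}.
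\end{proof}

Finally, we show that stretching tubes does not make $\omega_3$ large. The argument is in the spirit of Guth's bend-and-cancel construction \cite{Gu}.

\begin{lem}\label{lem:width}
Let $N=\{x_3\geq0\}\cup\{\infty\}$, with the round metric $h_0$. Fix finitely many disjoint closed Euclidean balls $B_4(c_i)$, each contained in $\{x_3>0\}$ or centred on $\{x_3=0\}$, and let $\rho_i=|x-c_i|$. There is a constant $C$, independent of $\ell$, such that $\omega_3(h)\leq C$ whenever
\[
h\leq h_0+\ell^2\sum_i\mathbf{1}_{\{2\leq\rho_i\leq3\}}\,d\rho_i^2 .
\]
\end{lem}

\begin{proof}
For $Q=q_0+q_1x_1+q_2x_2+q_3|x|^2$, let $S_Q$ be the zero set of $Q/(1+|x|^2)$ in $N$. The non-empty $S_Q$ are parametrized by the complement of an open ball in $\R\mathbb{P}^3$, whose boundary corresponds to points. They form a $3$-sweepout, and so do their images under any diffeomorphism. By the coarea formula, every surface $S$ satisfies
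\begin{equation}\label{eq:stretch}
|S|_h\leq|S|_{h_0}+\ell\sum_i\int_2^3\operatorname{length}_{h_0}(S\cap\{\rho_i=s\})\,ds .
\end{equation}

Let $\theta(z)=(2\operatorname{Re}z,\,|z|^2-1,\,2\operatorname{Im}z)/(1+|z|^2)$ for $z\in\mathbb{C}\cup\{\infty\}$. Given $\eps\in(0,1)$, let $(\gamma,\beta)$ be the $C^1$ function of $\rho$ which equals $(\rho,\eps)$ on $[2,3]$, equals $(0,1)$ outside $[1,4]$, and is cubic on $[1,2]$ and $[3,4]$. Then $\beta>0$, and
\[
F_\eps\big(c_i+\rho\,\theta(\gamma(\rho)+\beta(\rho)z)\big)=c_i+\rho\,\theta(z)
\]
defines a $C^1$ diffeomorphism of $N$, equal to the identity outside the balls. The surfaces $F_\eps(S_Q)$ are semialgebraic of bounded complexity. By Crofton's formula, their $h_0$-area is bounded independently of $\eps$ and $Q$.

We claim that for $S=F_\eps(S_Q)$ the integrals in \eqref{eq:stretch} tend to zero with $\eps$, uniformly in $Q$. Let $\eps_n\to0$ and $Q_n\to Q\neq0$. The polynomials $1+s^2$, $s^2$, $s^3-s$, $s^2+s^4$ are linearly independent, so $Q(c_i+s\theta(s))\neq0$ for all but finitely many $s$. For such $s$, the set $F_{\eps_n}(S_{Q_n})\cap\{\rho_i=s\}$ lies in a round circle which shrinks to $c_i+s\theta(\infty)$. Dominated convergence proves the claim.

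Given $\ell$, it remains to choose $\eps$ small and to approximate $F_\eps$ in $C^1$ by a smooth diffeomorphism.
\end{proof}

\section{Chains of necks}\label{sec:window}

In this section we prove Theorem \ref{thm:window}. We work in the collar $\Sigma\times(-2a,2a)$ of Lemma \ref{lem:collar}, where
\[
t\,\partial_tJ<0\quad\text{for }t\neq0,\qquad J\geq1-C|t|^3 .
\]
Let $S$ be a compact properly embedded surface bounding a region $\Omega$. The \textsl{profile} of $\Omega$ is the function
\[
v(t)=A^{-1}\big|\{p\in\Sigma:(p,t)\in\Omega\}\big|_{g_0}\in[0,1].
\]
We shall impose $m+1$ conditions on $v$ which force the area of $S$ to exceed $mA$.

Fix $m$, let $0<b<\min\{a/3,1/2\}$, and put $\eps=b^3$. Set
\[
\Theta(y)=\Big(1-\frac y\eps\Big)_+-\Big(1-\frac{1-y}{\eps}\Big)_+,\qquad w(\tau)=\Theta(v(b\tau)),
\]
and
\[
G(v)=\Big(\int_{-1}^1w(\tau)\tau^k\,d\tau\Big)_{k=0}^m\in\R^{m+1}.
\]
The map $G$ is continuous in $L^1$. Let $\mu>0$ be the least $L^1(-1,1)$ norm of a monic polynomial of degree $m$, and let $y_*=(0,\dots,0,\mu/2)$.

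\begin{lem}\label{lem:lower}
If $b$ is small enough, depending on $m$, there is $\delta>0$ such that $G(v)=y_*$ implies $|S|\geq mA+\delta$.
\end{lem}

\begin{proof}
The projection of $S$ to $(\Sigma,g_0)$ has Jacobian $|n^\perp|/J$. So $v$ has bounded variation on $I=(-b,b)$, and for Borel functions $f\geq0$ vanishing outside $I$,
\[
\int_Sf(t)|n^\perp|\geq(1-Cb^3)A\int_If\,d|Dv| .
\]
The coarea formula and the relative isoperimetric inequality in the slices give
\[
\int_Sf(t)|n^\top|\geq c\int_If\sqrt{v(1-v)}\,dt .
\]
Define
\[
\vartheta(y)^2=\frac{\eps}{\eps+y(1-y)},\qquad \Psi(y)=\int_0^y(1-\vartheta^2).
\]
Let $\theta(t)=\vartheta(v(t))$ at continuity points of $v$, and $\theta(t)=0$ at its jumps. By Cauchy--Schwarz, $1\geq(1-\theta^2)|n^\perp|+\theta|n^\top|$. By the chain rule, $(1-\theta^2)|Dv|\geq|D(\Psi\circ v)|$. Hence
\[
|S|\geq(1-Cb^3)A\,|D(\Psi\circ v)|(I)+c\int_I\vartheta(v)\sqrt{v(1-v)}\,dt .
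\]

Suppose that $w$ has at least $k$ sign changes, meaning that it takes alternating signs at $k+1$ points corresponding to continuity points of $v$. Then $v$ passes $k$ times between $[0,\eps]$ and $[1-\eps,1]$. Each passage contributes at least
\[
\Psi(1-\eps)-\Psi(\eps)\geq1-C\eps|\log\eps|
\]
to the variation of $\Psi\circ v$. For the second term, put $z=v(1-v)/\eps$. Then $1-|w|\leq\min\{1,2z\}$, so
\[
\vartheta(v)\sqrt{v(1-v)}=\sqrt{\frac{\eps z}{1+z}}\geq\frac{\sqrt\eps}{2}\,(1-|w|).
\]
Altogether, with constants independent of $b$,
\begin{equation}\label{eq:lower}
|S|\geq kA\big(1-Cb^3|\log b|\big)+c\,b^{5/2}\int_{-1}^1(1-|w|).
\end{equation}

Now assume $G(v)=y_*$. Then $w$ is non-zero and orthogonal to all polynomials of degree less than $m$, so it has at least $m$ sign changes. If it has more, we conclude from \eqref{eq:lower} with $k=m+1$. Otherwise there is a monic polynomial $P$ of degree $m$, with roots in $[-1,1]$, such that $Pw$ has constant sign. Therefore
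\[
\frac\mu2=\int_{-1}^1|P||w|\geq\mu-2^m\int_{-1}^1(1-|w|).
\]
The last term of \eqref{eq:lower} is thus at least $c\,2^{-m-1}\mu\,b^{5/2}$. For small $b$ this exceeds $CmA\,b^3|\log b|$.
\end{proof}

\begin{rmk}
This is where $\lambda_1=0$ is needed. For an unstable disc the loss in \eqref{eq:lower} would be of order $b^2$ and the argument would fail, in accordance with the catenoid estimate of Ketover--Marques--Neves \cite{KMN}.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{thm:window}]
We construct a family whose boundary links the set $\{G=y_*\}$.

\medskip
\noindent\fbox{Step 1: The family.} Let $X=[-1,1]^{m}\times[0,1]$, with points $\xi=(\sigma_1,\dots,\sigma_{m-1},s,\lambda)$, and write $\sigma^\pm=\max\{\pm\sigma,0\}$. Define $y_1\leq\dots\leq y_m$ by
\[
y_1+y_m=s,\qquad y_{i+1}-y_i=\frac{\lambda}{m-1}+\sigma_i^- .
\]
The sheets will lie at the heights $t_i=a\tanh y_i$. The $i$-th neck will occupy the fraction $e_i=\sigma_i^+/4$ of a slice; we also set $e_0=e_m=0$. Accordingly, let $u_\xi$ vanish outside $(t_1,t_m)$, and on $(t_i,t_{i+1})$ let it equal $1-e_i$ for odd $i$ and $e_i$ for even $i$.

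For small $\kappa>0$ we smooth $u_\xi$ as follows. Replace $t_i$ by $t_i+3i\kappa$, replace $e_i$ by $e_i+\kappa$ for $0<i<m$, and replace the outer value $0$ by $-\kappa$. Then convolve with a mollifier that is positive exactly on $(-\kappa,\kappa)$. The resulting function $u=u_{\xi,\kappa}$ is less than $1$. It is positive on exactly one interval, at whose endpoints $u'\neq0$.

By Moser's theorem, we may identify $\Sigma$ with the unit hemisphere $\{p_3\geq0\}$ so that the area forms are proportional. Let $x(p)=(1+p_1)/2$. Then $\{x<y\}$ has area $Ay$, and $\{x=y\}$ has length at most $C\sqrt{y(1-y)}$. The equation $x(p)=u(t)$ defines a smooth sphere in $S^2\times\R$, symmetric under $p_3\mapsto-p_3$. Its half
\[
\Phi_\kappa(\xi)=\{(p,t)\in\Sigma\times(-2a,2a): x(p)=u(t)\}
\]
is a properly embedded disc, which depends continuously on $\xi$. The side $\{x<u\}$ has profile $u^+$. As $\kappa\to0$, we have $u^+\to u_\xi$ in $L^1$, uniformly in $\xi$.

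\medskip
\noindent\fbox{Step 2: Upper bounds.} Let $\bar J(t)=\max_pJ(p,t)\leq1$. From $1\leq|n^\perp|+|n^\top|$ we get
\[
|\Phi_\kappa(\xi)|\leq A\int\bar J\,|(u^+)'|\,dt+C\int\sqrt{u^+(1-u^+)}\,dt .
\]
Up to an error $o(1)$, uniform in $\xi$ as $\kappa\to0$, the right-hand side is at most
\[
A\sum_{i=1}^m\bar J(t_i)(1-e_{i-1}-e_i)+C\sum_{i=1}^{m-1}\sqrt{e_i}\,(t_{i+1}-t_i).
\]
If $e_i>0$ then $t_{i+1}-t_i\leq a\lambda/(m-1)$. Young's inequality bounds the second term by $A\sum e_i+C_1\lambda^2/m$, with $C_1$ independent of $m$. Since $1-e_{i-1}-e_i\geq1/2$, we obtain
\begin{equation}\label{eq:upper}
|\Phi_\kappa(\xi)|\leq mA-A\sum_ie_i-\frac A2\sum_i\big(1-\bar J(t_i)\big)+\frac{C_1\lambda^2}{m}+o(1).
\end{equation}

Every $\xi\in\partial X$ satisfies one of the following:
\begin{equation}\label{eq:faces}
\lambda=0;\qquad e_i=\tfrac14\ \text{ for some }i;\qquad |t_i|\geq\tfrac a3\ \text{ for some }i .
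\end{equation}
Indeed, if $\lambda=1$, $|s|=1$ or some $\sigma_i=-1$, then $\max_i|y_i|\geq1/2$, and $\tanh(1/2)>1/3$. In the last two cases of \eqref{eq:faces}, the negative terms in \eqref{eq:upper} are bounded away from zero independently of $m$. So there is $m_0$ such that, for $m\geq m_0$,
\begin{equation}\label{eq:bounds}
\max_{\partial X}|\Phi_\kappa|\leq mA+o(1),\qquad \max_X|\Phi_\kappa|\leq mA+\frac{C_1}{m}+o(1).
\end{equation}

\medskip
\noindent\fbox{Step 3: Linking.} Fix an even $m\geq m_0$, and then $b$ and $\delta$ as in Lemma \ref{lem:lower}. We claim that $\xi\mapsto G(u_\xi)$ maps $\partial X$ to $\R^{m+1}\setminus\{y_*\}$ with degree $\pm1$.

Let $P_*$ be a monic polynomial of degree $m$ with $L^1$ norm $\mu$. By the first variation, $\sgn P_*$ is orthogonal to polynomials of lower degree. In particular $P_*$ has $m$ simple roots in $(-1,1)$. No other monic $P$ of degree $m$ has this orthogonality property: it gives $\int|P|=\int P_*\sgn P\leq\mu$, and equality forces $\sgn P=\sgn P_*$.

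Suppose that $\xi\in\partial X$ and that $G(u_\xi)$ lies on the ray $\{(0,\dots,0,y):y\geq\mu/2\}$. Then the associated function $w$ has at least $m$ sign changes. This requires the $t_i$ to be distinct points of $(-b,b)$, and $e_i<\eps$ for all $i$. By \eqref{eq:faces}, $\lambda=0$. As the $t_i$ are distinct, all $\sigma_i$ are negative and all $e_i$ vanish. So $w=\sgn\prod_i(\tau-t_i/b)$. Hence the numbers $t_i/b$ are the roots of $P_*$, and $G(u_\xi)=(0,\dots,0,\mu)$.

Exactly one $\xi$ has these properties. It lies in the interior of the face $\{\lambda=0\}$, because $|t_i|<a/3$ gives $|y_i|<1/2$. Near it, $t_1,\dots,t_m$ are coordinates on this face. In these coordinates the first $m$ components of $G$ have Jacobian matrix $\big(2(-1)^{i-1}b^{-1}(t_i/b)^k\big)$, which is invertible by Vandermonde's formula. Thus the image of $\partial X$ misses $y_*$ and crosses the ray once, transversally. The claim follows.

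\medskip
\noindent\fbox{Step 4: Conclusion.} Take $\kappa$ so small that the claim also holds for the profiles of $\Phi_\kappa$, and that the errors in \eqref{eq:bounds} are less than $\min\{\delta,1/m\}$. Any family homotopic to $\Phi_\kappa$ relative to $\partial X$ inherits a continuous choice of sides. By Step 3 it has a member with $G=y_*$. Lemma \ref{lem:lower} then shows that the min-max value $L$ satisfies
\[
\max_{\partial X}|\Phi_\kappa|<mA+\delta\leq L\leq mA+\frac{C_1+1}{m},
\]
and Theorem \ref{thm:minmax} applies.
\end{proof}

\section{Model metrics}\label{sec:model}

In this section and the next, $(M,g)$ is a mean convex ball with finitely many minimal discs. By Lemma \ref{lem:collar}, each of them is of one of three types, according to the behaviour of $J$ for small $t\neq0$:
\begin{itemize}
\item \textsl{expanding}, if $t\,\partial_tJ<0$;
\item \textsl{contracting}, if $t\,\partial_tJ>0$;
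\item \textsl{mixed}, if $\partial_tJ<0$ after possibly reversing $t$.
\end{itemize}

Let $O$ be as in Lemma \ref{lem:outer}. Consider the components of $M\setminus\Gamma$, where $\Gamma$ ranges over the contracting discs disjoint from $O$. Let $W$ be any one of them that is minimal under inclusion, or $W=M$ if there is no such disc. Then
\[
K=W\setminus O
\]
contains no minimal sphere and no contracting disc. Its frontier consists of finitely many stable spheres and at most one stable disc. Let $\E$ be the set of expanding discs contained in $K$.

\begin{prop}\label{pro:model}
There are a constant $\Lambda_0$ and a neighbourhood $U\subset K$ of the discs of $\E$ with the following property. For every $\Lambda$ there is a mean convex ball $(N,h)$, containing $(U,g)$ as a relatively open subset, such that:
\begin{enumerate}
\item every minimal disc or sphere of $(N,h)$ of area at most $\Lambda$ belongs to $\E$;
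\item $\omega_3(h)\leq\Lambda_0$.
\end{enumerate}
\end{prop}

\begin{proof}
We replace each component of the frontier of $K$ by a long capped tube, and then make a small conformal change.

\medskip
\noindent\fbox{Step 1: The ends.} Let $\Gamma$ be a component of the frontier. Choose its collar so that $K$ lies on the side $t<0$. Then $\partial_tJ<0$ on $\Gamma\times[-a,0)$. We take $a$ so small that these collars are disjoint from each other and from all minimal discs contained in $K$.

In the metric $\tilde g=g/J$ all slices have the same area form. Attach to $\overline K$ the set $\Gamma\times[0,3)$, together with a tip at $t=3$. We identify $\Gamma$ with the unit sphere or upper hemisphere, and regard $3-t$ as the radial coordinate of $\R^3$ near the tip. Extend $\tilde g$ smoothly to a metric of the form \eqref{eq:coord}, with data $\tilde\varphi$ and $\tilde J$, such that:
\begin{itemize}
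\item $\tilde J=1$ for $t\leq2$, and $\partial_t\tilde J<0$ for $2<t<3$;
\item $\tilde g$ is independent of $t$ for $1\leq t\leq2$;
\item $\tilde g=e^{-2x_3}|dx|^2$ near the tip.
\end{itemize}

If $\Gamma$ is a disc, we also need the new boundary to be mean convex. Its mean curvature is the geodesic curvature of the boundary of the slice plus $\partial_\eta\log\tilde\varphi$, where $\eta$ is the outward conormal. This is positive near $t=0$ and near the tip. We make it positive in between by multiplying $\tilde\varphi$ by $e^{\zeta(t)f(p)}$. Here $\partial_\eta f$ is large, and $\zeta\in C_c^\infty(0,3)$ is non-negative and equals $1$ except near the endpoints. The three properties above are unaffected.

Doing this for every $\Gamma$ produces a smooth ball $N$. We call the sets $\{t>-a\}$, tips included, its \textsl{ends}.

Fix a smooth non-increasing $\chi$ which equals $1$ on $(-\infty,-1]$, is positive on $(-1,0)$ and vanishes on $[0,\infty)$. Fix also a non-zero $\beta\geq0$ in $C_c^\infty(1,2)$. For small $r>0$ and $\ell\geq1$, define a smooth metric $h_{r,\ell}$ on $N$ as follows. Outside the ends it is $g$. For $-a<t\leq0$ it is
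\[
J_r\tilde g,\qquad J_r=1+\chi(t/r)(J-1).
\]
For $t\geq0$ it is $\tilde g$ with $\tilde\varphi$ multiplied by $1+\ell\beta(t)$.

The area form of the slices is constant for $0\leq t\leq2$, and has negative $t$-derivative on the rest of each end. Since $J-1=O(t^2)$, the conformal factor $J_r/J$ tends to $1$ in $C^1(\overline K)$ as $r\to0$. In particular $h_{r,\ell}$ is mean convex for small $r$.

By the disc theorem, we can identify $N$ with the ball of Lemma \ref{lem:width} so that $\rho_i=4-t$ on the part $\{1\leq t\leq2\}$ of the $i$-th end. A fixed multiple of $h_{r,\ell}$ then satisfies the hypothesis of that lemma. So there is $\Lambda_0$ with $\omega_3(h_{r,\ell})\leq\Lambda_0/2$ for all $r$ and $\ell$.

\medskip
\noindent\fbox{Step 2: Choice of $\ell$ and $r$.} Given $\Lambda$, we claim that the following holds for $\ell$ large and $r$ small. Every minimal disc or sphere $S$ for $h_{r,\ell}$, of area at most $\Lambda$, either lies in an end or is a minimal disc of $(M,g)$ contained in $K$.

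Suppose that $S$ does not lie in an end. Each region $\{1\leq t\leq2\}$ is isometric to a piece of a fixed translation-invariant cylinder, of length comparable to $\ell$. By the monotonicity formula, which holds up to the boundary \cite{GJb}, $S$ cannot cross it if $\ell$ is large. The slices with $0\leq t\leq2$ are minimal, so (MP), applied to $-t$, shows that $S$ misses $\{t\geq0\}$. Thus $S\subset K$. If $S$ also misses the regions $\{t\geq-r\}$, it is minimal for $g$, and it is a disc because $K$ contains no minimal sphere.

So if the claim fails, there are $r_n\to0$ and such surfaces $S_n$ which meet $\{t\geq-r_n\}$ in the collar of one fixed $\Gamma$. The conformal factors tend to $1$ in $C^1$. Hence, with respect to $g$, the $S_n$ are orthogonal to $\partial M$ and their mean curvature tends uniformly to zero. A subsequence converges to a varifold $V$, stationary for tangential fields, and integral in the interior by Allard's compactness theorem. By monotonicity, $\spt V$ is the Hausdorff limit of the $S_n$. It is therefore a connected subset of $\overline K$ which meets $\Gamma$ and is not contained in $\Gamma$. This contradicts Lemma \ref{lem:sw}.

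\medskip
\noindent\fbox{Step 3: Removing the slices and the mixed discs.} We define a smooth function $\psi$ on $N$. On each end, it is a non-increasing function of $t$ which vanishes near $t=-a$, is constant near the tip, and has negative derivative on $[0,2]$.

For each mixed disc $\Sigma\subset K$, choose a small closed ball centred at an interior point of $\Sigma$. We require it to be disjoint from the closures of the ends, from the other minimal discs in $K$, and from the other chosen balls. In this ball let $\psi$ have compact support and equal $-t\zeta(p)$ near $\Sigma$, where $\zeta\geq0$ is a non-zero bump function. Elsewhere set $\psi=0$.

Let $U$ be a neighbourhood of the discs of $\E$ which misses the ends and these balls. It does not depend on $\Lambda$. Put
\[
h=e^{2\eps\psi}h_{r,\ell}.
\]
For small $\eps>0$ this metric is mean convex and satisfies (2). On the ends, and on a collar of each mixed disc that is independent of $\eps$, the area form of the slices is non-increasing in $t$ and no slice is minimal. By (MP), none of these open sets contains a minimal disc or sphere for $h$.

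Suppose that (1) fails for surfaces $S_n$ and $\eps_n\to0$. By Theorem \ref{thm:cpt} we may assume that $S_n\to S$, where $S$ is as in Step 2. By the previous paragraph, $S$ neither lies in an end nor is mixed. Hence $S\in\E$. For large $n$ we then have $S_n\subset U$, so $S_n$ is one of the finitely many minimal discs of $(M,g)$. Thus $S_n=S$ eventually, a contradiction.
\end{proof}

\section{Existence of three discs}\label{sec:three}

We can now prove Theorem \ref{thm:finite}, and with it Theorem \ref{thm:three}.

\begin{proof}
Let $A_1,\dots,A_q$ be the areas of the discs in $\E$. We always apply Proposition \ref{pro:model} with $\Lambda$ larger than all of them.

\medskip
\noindent\fbox{Step 1: Any two discs of $\E$ intersect.} Suppose that two are disjoint. In $(N,h)$, replace each by a nearby slice on the side facing the other, and let $R$ be the region between these two slices. Their mean curvature vectors point into $R$.

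Minimize area among the discs in $R$, with boundary on $\partial N$, that are isotopic to the slices. The infimum is positive because these discs separate the two slices. By \eqref{eq:div}, fields of the form $(t_1-t)_+^2\partial_t$ push every surface a definite distance away from the two slices without increasing its area. So by \cite{MSY} and its free boundary version \cite{Jo,Li,FS}, a minimizing sequence converges as varifolds to a disjoint union of minimal discs and spheres, with multiplicities, away from the slices.

Each component has area at most $\Lambda$, so it belongs to $\E$. Take an isotopy, supported in a thin collar of one component, which moves it to a nearby slice. As the component is expanding, this isotopy strictly lowers the limit of the areas of the minimizing sequence. This is a contradiction.

\medskip
\noindent\fbox{Step 2: Every disc of $\E$ is unstable.} Otherwise some $\Sigma\in\E$, of area $A$, has $\lambda_1=0$. Let $m_0$ and $C$ be given by Theorem \ref{thm:window} for a collar inside $U$. They do not depend on $\Lambda$.

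For small $\eta>0$, consider the even $m$ for which $(mA,mA+\eta)$ contains a multiple of $A_i$. If $A/A_i$ is rational, there are none. If it is irrational, they have density $\eta/A_i$ among the even integers, by equidistribution. Take $\eta$ with $\sum_i\eta/A_i<1$. We find an even $m\geq m_0$, with $C/m<\eta$, for which this interval contains no multiple of any $A_i$.

Now choose $\Lambda>mA+\eta$ and apply Theorem \ref{thm:window} in $(N,h)$. The resulting surfaces belong to $\E$, and by Step 1 there is only one of them. So the interval contains a multiple of some $A_i$, a contradiction.

\medskip
\noindent\fbox{Step 3: The three widths.} Choose $\Lambda>\Lambda_0$. By Theorem \ref{thm:minmax} and Steps 1 and 2, every min-max value less than $\Lambda$ of a $k$-sweepout of $(N,h)$ is one of the $A_i$. Hence
\[
\omega_1(h),\ \omega_2(h),\ \omega_3(h)\in\{A_1,\dots,A_q\}.
\]
It remains to show that these numbers are distinct. We combine the Lusternik--Schnirelmann argument with a perturbation in the manner of Irie--Marques--Neves \cite{IMN}.

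Let $\psi\geq0$ be supported in the interior of $N$, away from the discs of $\E$, and equal to $1$ on a small ball $B$. Put $h_\eps=(1+\eps\psi)h$. By Theorem \ref{thm:cpt}, for small $\eps$ the minimal discs and spheres for $h_\eps$ of area at most $\Lambda$ avoid $\spt\psi$, and so belong to $\E$. Thus $\omega_k(h_\eps)$ lies in the same finite set. By continuity, we can fix $\eps>0$ with $\omega_k(h_\eps)=\omega_k(h)$ for all $k$.

Let $k\in\{2,3\}$ and let $\Phi$ be a $k$-sweepout over $(X,Z)$. Subdivide $X$ finely. Let $X_2$ be the union of the closed cells containing some $x$ for which $\Phi(x)$ bisects the volume of $B$, and let $X_1\supset Z$ be the union of the other closed cells. On $X_2$, both sides fill at least a quarter of $B$. So $X_2\cap Z=\emptyset$, and $|\Phi(x)\cap B|_h\geq c$ on $X_2$, with $c>0$ independent of $\Phi$.

Over $X_1$, the side that fills less than half of $B$ is a section of the double cover, extending the one over $Z$. Hence $\alpha$ comes from $H^1(X,X_1;\mathbb{Z}_2)$. If $\alpha^{k-1}$ vanished on $(X_2\cup Z,Z)$, it would come from $H^{k-1}(X,X_2\cup Z;\mathbb{Z}_2)$, and then $\alpha^k=0$. So the restriction of $\Phi$ to $X_2\cup Z$ is a $(k-1)$-sweepout, and
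\[
\omega_{k-1}(h)\leq\max_{X_2}|\Phi|_h\leq\max_X|\Phi|_{h_\eps}-c\eps .
\]
Taking the infimum over $\Phi$ gives $\omega_{k-1}(h)\leq\omega_k(h)-c\eps$. Hence $\E$ contains three discs of distinct areas.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:seven}]
We may assume that there are finitely many minimal discs. Here $O=\emptyset$, and a strictly stable disc is contracting. Each of its sides contains an admissible choice of $W$, and therefore three minimal discs.
\end{proof}

\section{A ball without minimal discs}

We turn to Theorem \ref{thm:none}. Let $g$ be a bumpy metric of positive sectional curvature on $S^3$ \cite{Wh91}. By \cite{CS} it has finitely many embedded minimal spheres. Fix a point $p$ which lies on none of them, and let $\rho$ be the distance from $p$. We show that $M_r=\{\rho\geq r\}$ contains no minimal disc when $r$ is small.

The main point is an area bound independent of $r$. We follow Choi--Wang \cite{CW} and Fraser--Li \cite{FL}, using the weighted Reilly formula of Li--Xia \cite{LX} with a logarithmic weight that compensates for the concavity of $\partial M_r$.

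\begin{proof}[Proof of Theorem \ref{thm:none}]
Suppose that $D\subset M_r$ is a minimal disc. All constants below are independent of $r$ and $D$.

\medskip
\noindent\fbox{Step 1: The weight.} Let $f$ be smooth on $S^3\setminus\{p\}$ and equal to $\log\rho+\rho$ near $p$. Put
\[
V=1+\eps f,\qquad\eps=(1-r-\log r)^{-1}.
\]
For small $r$ we have $\eps\leq V\leq2$ on $M_r$, and $V=\eps$ on $\partial M_r$. Since $\nabla^2\rho=\rho^{-1}(g-d\rho^2)+O(\rho)$, we have $(\Delta f)g-\nabla^2f\geq g/(2\rho)$ near $p$. It follows that, for some $\kappa>0$,
\[
Q:=V\Ric-\nabla^2V+(\Delta V)g\geq\kappa g\qquad\text{on }M_r .
\]
Indeed, where $V\geq1/2$ we have $Q\geq\frac12\Ric-C\eps g$. Where $V<1/2$ we have $\rho<e^{-1/(2\eps)}$, so $\eps/(2\rho)$ is large.

For a surface with unit normal $\nu$, let $\mathrm{II}=\nabla\nu$ and $\mathcal B=V\,\mathrm{II}-(\partial_\nu V)g$. On $\partial M_r$, with $\nu=-\nabla\rho$, we get
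\[
\mathcal B=\eps\big(-r^{-1}g+O(r)\big)+\eps(r^{-1}+1)g\geq0 .
\]

\medskip
\noindent\fbox{Step 2: An eigenvalue estimate.} Let $\lambda$ be the first positive Neumann eigenvalue of
\[
-\dv_D(V^2\nabla z)=\lambda Vz ,
\]
and let $z$ be an eigenfunction. Since $\mathcal B$ changes sign with $\nu$, one side $\Omega$ of $D$ satisfies $\int_DV^2\mathcal B(\nabla z,\nabla z)\geq0$ for its outward normal. Solve
\[
\dv(V^2\nabla u)=0\ \text{ in }\Omega,\qquad u=z\ \text{ on }D,\qquad\partial_\nu u=0\ \text{ on }\partial\Omega\setminus D.
\]
Doubling across $\partial M_r$ turns this into a Dirichlet problem with Lipschitz coefficients and with $C^{1,1}$ domain and data. So $u\in C^1(\overline\Omega)\cap W^{2,2}(\Omega)$, and the edge $\partial D$ does not contribute to the integrations by parts below.

The tensor $T=V\nabla^2u+dV\otimes du+du\otimes dV$ is trace-free. Direct differentiation gives $\dv T-d\tr T=Q(\nabla u,\cdot)$, and hence
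\begin{equation}\label{eq:reilly}
\dv\big(V^2T(\nabla u,\cdot)\big)=V|T|^2+V^2Q(\nabla u,\nabla u).
\end{equation}
On a smooth face of $\partial\Omega$, with mean curvature $H$, write $q=\partial_\nu u$ and use bars for tangential derivatives. Using $\tr T=0$ to compute $T(\nu,\nu)$, we find
\[
V^2T(\nabla u,\nu)=V^2\langle\bar\nabla u,\bar\nabla(Vq)\rangle-Vq\,\overline{\dv}(V^2\bar\nabla u)-V^2\mathcal B(\bar\nabla u,\bar\nabla u)-V^3Hq^2 .
\]
On $\partial\Omega\setminus D$ this is non-positive, as $q=0$. On $D$ we have $H=0$, and we integrate the first term by parts. Integrating \eqref{eq:reilly} therefore yields
\[
\kappa\int_\Omega V^2|\nabla u|^2\leq2\lambda\int_DV^2zq=2\lambda\int_\Omega V^2|\nabla u|^2 .
\]
So $\lambda\geq\kappa/2$.

\medskip
\noindent\fbox{Step 3: The limit $r\to0$.} By Hersch's balancing argument, there is an injective conformal map $F:D\to S^2$ with $\int_DVF=0$. Using its components as test functions gives
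\[
\frac\kappa2\int_DV\leq\int_DV^2|\nabla F|^2\leq32\pi .
\]
This bounds the area of $D$ outside any fixed neighbourhood of $p$, once $r$ is small. Now let $\phi$ be a smooth function on $S^3$ equal to $\rho^2$ near $p$. Then $\Delta_D\phi\geq1$ near $p$, $|\Delta_D\phi|\leq C$ everywhere, and
\[
\int_D\Delta_D\phi=-2r\operatorname{length}(\partial D)\leq0 .
\]
Hence $|D|\leq C$. As $\partial M_r$ is concave, $\partial D$ has negative geodesic curvature, so Gauss--Bonnet also bounds the total curvature of $D$.

Suppose that there are such discs $D_n\subset M_{r_n}$ with $r_n\to0$. By the compactness and removable singularity theorems of \cite{CS,Wh87}, a subsequence converges to a closed embedded minimal surface in $S^3$. The convergence is smooth, with multiplicity, away from $p$ and finitely many other points. Lifting curves as in Theorem \ref{thm:cpt} shows that the limit has genus zero.

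Small geodesic spheres about $p$ are convex, so $D_n$ meets every sphere $\{\rho=s\}$ with $r_n<s<s_0$, for a fixed $s_0>0$. The limit therefore passes through $p$. This contradicts the choice of $p$.
\end{proof}

\end{document}
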